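# There is no enforceable II₁ factor

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is no enforceable II₁ factor, and that existentially closed II₁ factors have continuum many first-order theories. Both proofs omit types by Baire category. To produce the types, we prove a stable form of Higman's embedding theorem: every finitely generated recursively presented group $H$ embeds in a finitely presented group whose approximate representations, in any semifinite von Neumann algebra, are close on $H$ to exact ones.

## 1. Introduction

A tracial von Neumann algebra $M$ is *existentially closed* (e.c.) if every finite system of strict inequalities between traces of words in unitaries, with parameters in $M$, that is solvable in a tracial extension of $M$ is solvable in $M$. Separable e.c. algebras are McDuff II₁ factors. They are also *locally universal*: their ultrapowers contain every separable tracial algebra [GHS, FGHS].

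A II₁ factor is *enforceable* if its isomorphism type can be forced in Goldbring's model-building game. Such a factor would be e.c. and would embed into every e.c. factor [Go1]. We settle two problems.

1. Is there an enforceable II₁ factor? See [Go1] and [Go2, Question 3.18].
2. Are there two e.c. II₁ factors that are not elementarily equivalent? This is the first part of [GH, Question 5.9].

**Previous results.** Goldbring [Go1] proved that the hyperfinite factor $\mathcal R$ is enforceable if and only if the Connes embedding problem has a positive answer. So $\mathcal R$ is not enforceable, by [JNVWY]. Peterson [Pe] proved in 2026 that an enforceable factor exists if and only if some finitely generic factor is super McDuff. He also proved that a locally universal factor with the Jung property would be enforceable. Existence remained open.

For groups, the first question has a negative answer [Ho, GKL] and the second a positive answer [Ma]. Those proofs rely on solving equations exactly, whereas existential closedness of a factor provides only approximate solutions.

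**New results.**

**Theorem A.** *For every separable tracial von Neumann algebra $N$ there is a separable e.c. II₁ factor $M$ such that no locally universal II₁ factor embeds into both $M$ and $N$. In particular, there is no enforceable II₁ factor.*

By [Pe], it follows that no finitely generic factor is super McDuff, and that no separable locally universal factor has the Jung property.

**Theorem B.** *There are $2^{\aleph_0}$ separable e.c. II₁ factors that are pairwise not elementarily equivalent. They are distinguished by $\exists\forall\exists$-sentences.*

We do not address the variant of question 2 for $\mathcal R^\omega$-embeddable factors.

For a von Neumann algebra $N$ with a faithful normal semifinite trace $\tau$, put $\widetilde N=N\bar\otimes B(\ell^2)$, with trace $\tau\otimes\mathrm{Tr}$, and regard $N$ as its upper left corner. For $u\in U(N)^S$ and a word $w$ in $S$, let $u_w$ be the value of $w$ at $u$. Given a finite presentation $\langle S\mid \mathrm{Rel}\rangle$, put
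$$\operatorname{def}(u)=\max_{r\in \mathrm{Rel}}\|u_r-1\|_2 .$$

**Theorem C.** *Let $H$ be a recursively presented group with finite generating set $X$. There are a finitely presented Kazhdan group $G=\langle S\mid\mathrm{Rel}\rangle$ containing $H$, words in $S$ representing the elements of $X$, and a constant $C$, with the following property. For every $(N,\tau)$ and $u\in U(N)^S$ there is a representation $\rho:H\to U(\widetilde N)$ with*
$$\|\rho(h)-(u_h\oplus1)\|_2\le C\operatorname{def}(u)\qquad(h\in X).$$

**Method and credit.** We use the key idea of Eagle [Ea]: omitting a metric type is a Baire category argument. If the type cannot be omitted generically, its metric thickenings are realized densely in some open set. For representations of a Kazhdan group, we show that such an open set yields an algorithm (§6). Theorem C supplies representations for which no such algorithm exists (§7). The recursion theory follows arguments of Macintyre, Miller, Belegradek and Ziegler for groups; see [Ho].

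Theorem C (§§3–5) is proved by repeatedly halving the defect. Errors of small operator norm are removed cohomologically, as in [DGLT]. The remaining errors are removed by studying representations modulo $L^2$, in the spirit of Voiculescu's work on normed ideals.

Proposition 4.2 is an analogue of Kun's decomposition [Ku]. Combining dilation with property (T) comes from [ISW], and the use of $L^p$ for $p$ near 2 goes back to Fisher and Margulis. The group construction borrows from [BDH, FH]. Similar elementary groups occur in OpenAI's non-sofic group; see [FF]. Non-hyperlinear groups were constructed in [ALT]. We use neither that result nor [JNVWY].

## 2. Conventions and quoted results

A projection is called *finite* if it has finite trace. Put $J=J(N)=N\cap L^2(N)$, and write $x\equiv y$ if $x-y\in J$. The letter $C$ denotes constants that may change from line to line. We fix a free ultrafilter $\omega$ on $\mathbb N$. We use the following results.

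* If $\Gamma=\langle Y\rangle$ is Kazhdan, there is $\kappa$ such that, in every orthogonal or unitary representation, both $\sup_g\|g\xi-\xi\|$ and the distance from $\xi$ to the invariant vectors are at most $\kappa\max_{s\in Y}\|s\xi-\xi\|$. Every 1-cocycle is a coboundary [BHV].
* $\mathrm{EL}_3(R)$ is Kazhdan for every finitely generated unital ring $R$ [EJ].
* If $F/K$ is Kazhdan, with $F$ free of finite rank, then so is $F/\langle\!\langle K_0\rangle\!\rangle$ for some finite $K_0\subset K$ [Sh].
* Every finitely generated recursively presented group embeds in a finitely presented group [Hi].
* Every permutation of a countably infinite set is a commutator [Or].
* Every unital completely positive map from a separable C\*-algebra to $N$ is the upper left corner of a unital representation in $\widetilde N$ [Ka].
* For self-adjoint $x,y\in J$ there is a measure $\mu$ such that $\|f(x)-g(y)\|_2^2=\int|f(a)-g(b)|^2d\mu(a,b)$, whenever $f(0)=g(0)=0$ and $f(x),g(y)\in L^2$. This is Connes' joint distribution [Co].

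The last fact gives $\|f(x)-f(y)\|_2\le\mathrm{Lip}(f)\|x-y\|_2$. Using $2\times2$ matrices, it also gives $\||x|-|y|\|_2\le\sqrt2\|x-y\|_2$ for all $x,y\in J$.

## 3. The group

**Proposition 3.1.** *Let $H$ be finitely presented. There are a finitely presented Kazhdan group $G\supset H$, endomorphisms $\sigma,\alpha$ of $G$, a Kazhdan subgroup $P$ generated by finitely many involutions, and elements $j,g_0,g_1$ centralizing $\sigma(G)$, with the following properties. Here $P'=jPj^{-1}$, $P_i=g_iPg_i^{-1}$ and $P_i'=g_iP'g_i^{-1}$.*

* *(a) $\sigma$ is the identity on $H$.*
* *(b) $j^2=1$, $[P,P']=1$ and $\alpha(G)\subset P$.*
* *(c) $P_i\subset P$ and $P'\subset P_i'$ for $i=0,1$, and $P_1\subset P_0'$.*
* *(d) $\sigma(x)=\alpha(x)\cdot j\alpha(x)j^{-1}$ and $\alpha(x)=g_0\alpha(x)g_0^{-1}\cdot g_1\alpha(x)g_1^{-1}$.*

*In particular $\sigma(G)\subset PP'$ and $[P_0,P_1]=1$.*

*Proof.* Let $\Omega=\mathbb N\times H$, with $H$ acting on the second coordinate. Fix an $H$-equivariant identification $\Omega\cong\mathbb N\times\Omega$. Let $\mathcal E$ be the endomorphism ring of the $\mathbb F_2$-vector space with basis $\Omega$. The identification gives a ring endomorphism $\sigma(r)=1\otimes r$ of $\mathcal E$ that fixes $H$ pointwise.

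For $B\subset\mathbb N$, let $e_B$ be the coordinate idempotent of $B\times\Omega$. Partition $\mathbb N$ into infinite sets $A_0,A_1,A'$. Put $A=A_0\cup A_1$ and $\alpha(r)=e_A\sigma(r)$. Choose permutations $j,g_i$ of $\mathbb N$ with $j^2=1$, $jA=A'$ and $g_iA=A_i$. Acting on the first coordinate of $\mathbb N\times\Omega$, they commute with $\sigma(\mathcal E)$. Choose also $s,t\in\mathcal E$ with $ts=1$ and $st=e_A$.

A composite of two of the maps $\sigma,\alpha$ has the form $r\mapsto e_B\otimes r$ on $\mathbb N^2\times\Omega$, where $B$ is either $\mathbb N^2$ or an infinite, coinfinite subset. So each of the four composites is conjugate to $\sigma$ or $\alpha$ by a permutation of $\Omega$.

Write these four permutations, $j,g_0,g_1$, and the generators of $H$ as commutators of permutations. Let $\mathcal Y$ consist of the permutations used, their inverses, and $s,t$. The unital ring $R$ generated by $\mathcal Y\cup\sigma(\mathcal Y)\cup\alpha(\mathcal Y)$ is then invariant under $\sigma$ and $\alpha$.

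Let $G_0=\mathrm{EL}_3(R)$. Each $\gamma\in\{\sigma,\alpha\}$ induces the endomorphism $g\mapsto1+\gamma(g-1)$ of $G_0$. By Whitehead's lemma, $G_0$ contains $\mathrm{diag}(w,w,w)$ for every commutator $w$ of units. So it contains $H$, $j$, $g_0$, $g_1$ and the four conjugators, as scalar matrices.

Let $P$ be generated by the elementary matrices with entry in $e_ARe_A$. This ring is isomorphic to $R$ via $r\mapsto srt$. So $P$ is Kazhdan and is generated by finitely many elementary matrices, which are involutions. The groups $P',P_i,P_i'$ correspond in the same way to $A',A_i,\mathbb N\setminus A_i$. This gives (a)–(c), and (d) is checked on elementary matrices.

It remains to pass to a finitely presented group. Write $G_0=F/K$ with $F$ free of finite rank. Lift $\sigma,\alpha$ to $F$, and choose words for all the named elements and for the generators of $H$ and $P$. Choose a finite $K_0\subset K$ containing:

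* the relators of $H$ and the squares of the generators of $P$;
* enough relators to give property (T) to the whole group and to $P$;
* relations expressing, on generators, (a)–(d), the centralizing condition and the four conjugacies.

Let $K_1\subset K$ be the normal closure of $K_0\cup\sigma(K_0)\cup\alpha(K_0)$. The four conjugacies hold on all of $F$ modulo $\langle\!\langle K_0\rangle\!\rangle$, so $K_1$ is invariant under $\sigma$ and $\alpha$. Take $G=F/K_1$. The map $H\to G$ is injective because its composite with $G\to G_0$ is. ∎

Fix these data and a finite presentation $G=\langle S\mid\mathrm{Rel}\rangle$ until the proof of Theorem C is complete. Using a lift of $\sigma$ to the free group, put $(\sigma u)_s=u_{\sigma(s)}$.

## 4. Representations modulo $L^2$

In this section $N$ is semifinite and $\sigma$-finite, and $Q=Q(N)=N/J$. A *near-representation* of a group $\Gamma$ is a homomorphism $\pi:\Gamma\to U(Q)$.

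By functional calculus, projections and self-adjoint unitaries of $Q$ lift to elements of the same kind. If a projection $\bar e\in Q$ commutes with $\pi(\Gamma)$ and $e$ lifts it, then $\pi(\cdot)\bar e$ is a near-representation in $eNe$. We call it a *corner* of $\pi$.

Our goal is Proposition 4.6: for a near-representation $\pi$ of $G$, the composite $\pi\circ\sigma$ has lifts of arbitrarily small defect.

### A decomposition

For a unitary representation $U$ of a free group $F(Y)$ on $\mathcal H$, put $d\xi=(U_s\xi-\xi)_{s\in Y}$. Identify $b\in\mathcal H^Y$ with the cocycle on $F(Y)$ having these values on $Y$.

**Lemma 4.1.** *If $\Gamma=F(Y)/K$ is Kazhdan, with $Y$ finite, there are $c>0$ and a finite $K_0\subset K$ such that, for all $U$ and $b$,*
$$c\|b\|^2\le\|d^*b\|^2+\sum_{r\in K_0}\|b(r)\|^2 .$$

*Proof.* Otherwise an ultraproduct gives a cocycle with $\|b\|=1$, $d^*b=0$ and $b|_K=0$. For $r\in K$ we have $U_rb(g)=b(rg)=b(g\cdot g^{-1}rg)=b(g)$. So $b$ is a cocycle of $\Gamma$ in the closed span of its values. Hence $b=d\xi$, and $\|b\|^2=\langle d^*b,\xi\rangle=0$, a contradiction. ∎

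Until Lemma 4.5, $\Gamma$ is a Kazhdan group generated by a finite set $Y$ of involutions, and $\pi$ is a near-representation of $\Gamma$. Lift each $\pi(s)$, $s\in Y$, to a self-adjoint unitary $u_s$, acting by conjugation. Put
$$\|dx\|^2=\sum_{s\in Y}\|[u_s,x]\|_2^2\in[0,\infty],\qquad T=1-\frac{d^*d}{4|Y|}=\frac12+\frac1{2|Y|}\sum_{s\in Y}\operatorname{Ad}u_s .$$
We have the Leibniz inequality $\|d(xy)\|\le\|dx\|\|y\|+\|x\|\|dy\|$. On $L^2$ we have $0\le T\le1$, and therefore
$$|\langle(1-T^m)x,y\rangle|\le\tfrac m4\|dx\|\|dy\|.\tag{1}$$
For $x\in J$ we have $\|dTx\|^2\le\|dx\|^2-\|d^*dx\|^2/(4|Y|)$. So Lemma 4.1 gives $\theta\in(0,1)$ with
$$\|dTx\|^2\le\theta\|dx\|^2+\sum_{r\in K_0}\|[u_r,x]\|_2^2 .\tag{2}$$
The last sum is at most $C\|x\|^2$, because $u_r-1\in J$.

Let $I_\Gamma$ be the set of $\sigma$-weak limits of nets $(x_i)$ in $J$ with $\sup_i(\|x_i\|+\|dx_i\|)<\infty$. It contains $J$. It is a $*$-ideal of the algebra $\{x:\|dx\|<\infty\}$, which is the preimage of $\pi(\Gamma)'\cap Q$. Changing the lifts changes $\|dx\|$ by at most $C\|x\|$. So $I_\Gamma$ depends neither on the lifts nor on the generators.

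**Proposition 4.2.** *There are a projection $z\in N$ and an integer $m$ such that $1-z\in I_\Gamma$, $zI_\Gamma\subset J$, and*
$$\langle T^m\xi,\xi\rangle\le\tfrac34\|\xi\|_2^2,\qquad\|\xi\|_2^2\le m\|d\xi\|^2\qquad(\xi\in L^2(zNz)).\tag{3}$$

*Proof.* By (2), choose $m$ with $\|dT^mx\|\le\frac14\|dx\|+C\|x\|$ on $J$. Choose $b\in J$ with $0\le b\le1$ and support $1$. On $[0,\infty)$, the function $\varphi(t)=2t/(1+t)$ is operator monotone, 2-Lipschitz and bounded by 2. Define
$$y_0=0,\qquad y_{n+1}=T^m\varphi(y_n)+b .$$
The $y_n$ lie in $J$, increase, are bounded by 3, and satisfy $\|dy_{n+1}\|\le\frac12\|dy_n\|+C$. Their limit $y$ has support $1$ and satisfies $T^m\varphi(y)\le y$. Moreover $\chi(y)\in I_\Gamma$ for every Lipschitz $\chi$ with $\chi(0)=0$.

Put $a=(2/(1+y))^{1/4}$, $k=aya$ and $A(\xi)=aT^m(a\xi a)a$. The map $A$ preserves order, is a positive self-adjoint operator on $L^2$, and satisfies $A(k)\le k$. If $\xi\in L^1$ and $0\le\xi\le\lambda k$, then $\langle A^n\xi,\xi\rangle\le\lambda\tau(k\xi)$ for all $n$. So $\xi$ lies in the spectral subspace of $A$ for $[0,1]$. Such $\xi$ span a dense subspace, since $k$ has support $1$. Thus $A\le1$, that is,
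$$\langle T^m\xi,\xi\rangle\le\|a^{-1}\xi a^{-1}\|_2^2\qquad(\xi\in L^2).$$
Together with (1), this proves (3) with $z_0=1_{[0,1/2]}(y)$ in place of $z$.

Let $g=(\frac12-y)_+$, so that $\|dg\|<\infty$. Let $x\in I_\Gamma$, with approximating net $(x_i)$. The elements $|x_i^*g|\in z_0Jz_0$ have bounded $\|d(\cdot)\|$, hence bounded $L^2$-norm by (3). Therefore $gx\in J$.

Taking $x=y$ shows that $1_{[1/4,1/3]}(y)$ is finite. Put $z=1_{[0,1/4)}(y)\le z_0$. Then $z\in Ng$, so $zI_\Gamma\subset J$. Finally $1-z\equiv\chi(y)\in I_\Gamma$, where $\chi$ is Lipschitz, vanishes on $[0,\frac14]$ and equals 1 on $[\frac13,\infty)$. ∎

Thus the image $f_\Gamma\in Q$ of $1-z$ is the unit of the ideal $I_\Gamma/J$, and is canonical. The definition of $I_\Gamma$ gives the following rules, where $\pi$ may be defined on a larger group.

* $f_\Gamma$ is a central projection of $\pi(\Gamma)'\cap Q$.
* If $\Gamma\subset\Gamma_1$, then $f_{\Gamma_1}\le f_\Gamma$.
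* $f_{g\Gamma g^{-1}}=\pi(g)f_\Gamma\pi(g)^*$.
* The projection associated with a corner $\pi(\cdot)\bar e$ is $f_\Gamma\bar e$, for any lift of $\bar e$.

If $f_\Gamma=1$, then by taking real parts and convex combinations, and truncating, we obtain positive contractions in $J$ that tend strongly to $1$ with $\|d(\cdot)\|$ bounded. Call such a sequence a *cutoff sequence*.

**Lemma 4.3.** *For a near-representation of $PP'$ we have $f_Pf_{P'}=f_{PP'}$.*

*Proof.* By the rules above, $f_P$ and $f_{P'}$ commute with each other and with $\pi(PP')$, and both dominate $f_{PP'}$. Pass to the corner $f_Pf_{P'}-f_{PP'}$. There $f_P=f_{P'}=1$ and $f_{PP'}=0$, and we must show that $\tau(1)<\infty$.

Use $u_s,d$ for $P$ and $u'_s,d'$ for $P'$. Proposition 4.2 for $PP'$ gives $z$ with $1-z$ finite. By Hölder's inequality, $\|\xi-z\xi z\|_2\le C\|\xi\|_3$. So (3) yields
$$\|\xi\|_2\le C(\|d\xi\|+\|d'\xi\|+\|\xi\|_3)\qquad(\xi\in L^2).\tag{4}$$

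Let $x$ belong to a cutoff sequence for $P$, and let $0<\varepsilon<1$. Constants below do not depend on $x$. On $L^2_+$ consider the following functional, of Rudin–Osher–Fatemi type:
$$F(\eta)=V(\eta)+\varepsilon\big(\tfrac12\|\eta\|_2^2-\tau(x\eta)\big),\qquad V(\eta)=\sum_s\|[u'_s,\eta]\|_1 .$$
It is lower semicontinuous and strongly convex. So it has a minimizer $\xi$, and $F(\eta)-F(\xi)\ge\frac\varepsilon2\|\eta-\xi\|_2^2$. Since $[u_s,u'_t]\in J$ and $\|dx\|\le C$, we have $F(u_s\xi u_s)-F(\xi)\le C\|\xi\|_2$. Hence
$$\|d\xi\|^2\le C\varepsilon^{-1}\|\xi\|_2.\tag{5}$$

Next compare $\xi$ with $\xi_t=\xi c$, where $c=(1+t\xi)^{-1}=1-t\xi_t$ and $t>0$. For one generator $u'_s$, let primes denote conjugation by it, and put $D=\xi'-\xi\in L^1$. Then $\xi_t'-\xi_t=c'Dc$, and Cauchy–Schwarz gives
$$\|c'Dc\|_1\le\tfrac12\tau\big((c'^2+c^2)|D|\big)\le\|D\|_1-\tfrac t2\tau\big((\xi_t+\xi_t')|D|\big).$$
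Also $\|\xi\|_2^2-\|\xi_t\|_2^2\ge2t\tau(\xi_t^3)$ and $\tau(x(\xi-\xi_t))\le t\|\xi\|_2^2$. Since $\xi+\xi'\ge\pm D$, we have $\tau((\xi+\xi')|D|)\ge\|D\|_2^2$. Dividing $F(\xi_t)-F(\xi)\ge0$ by $t$ and letting $t\to0$ gives
$$\tfrac12\|d'\xi\|^2+\varepsilon\|\xi\|_3^3\le\varepsilon\|\xi\|_2^2.\tag{6}$$

By (4)–(6),
$$\|\xi\|_2\le C\big(\varepsilon^{-1/2}\|\xi\|_2^{1/2}+\varepsilon^{1/2}\|\xi\|_2+\|\xi\|_2^{2/3}\big).$$
Fix $\varepsilon$ small. Then $\|\xi\|_2\le C$. From $F(\xi)\le F(\xi+\eta)\le F(\xi)+F(\eta)+\varepsilon\tau(\xi\eta)$ we get $F(\eta)\ge-C\|\eta\|_2$.

Take $\eta=y^2$, with $y$ in a cutoff sequence for $P'$. Then $V(y^2)\le C\|y\|_2$ and $\|y^2\|_2\le\|y\|_2$, so
$$\tau(xy^2)\le\tfrac12\|y\|_2^2+C\|y\|_2 .$$
Letting $x\to1$ gives $\|y\|_2\le C$. Letting $y\to1$ gives $\tau(1)<\infty$. ∎

### Cutting and lifting

**Lemma 4.4.** *If $f_\Gamma=1$, there are finite projections $p_i\to1$ strongly with $\|dp_i\|\to0$.*

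*Proof.* For $h\in J$ with $0\le h\le1$, Connes' joint distribution gives
$$\int_0^1\|d\,1_{(t,1]}(h^2)\|^2dt\le C\|dh\|\|h\|_2,\tag{7}$$
$$\int_{1/3}^{2/3}\|d\,1_{(t,1]}(h)\|^2dt\le C\big(\|dh\|^2+\|dh\|\|h-h^2\|_2\big).\tag{8}$$
For (7), integrate $|a^2-b^2|=|a-b|(a+b)$. For (8), suppose the interval between $a$ and $b$ meets $[\frac13,\frac23]$. Then either $|a-b|\ge\frac16$ or $a\in[\frac16,\frac56]$, so its length is at most $6|a-b|^2+8|a-b|a(1-a)$.

*Step 1: improving a projection.* Let $p$ be a finite projection and $h=T^mp$. By (1) and (2),
$$\|h-h^2\|_2^2\le\tau(h-h^2)\le m\|dp\|^2,\qquad\|dh\|^2\le\theta^m\|dp\|^2+E(p),$$
where $E(p)=\sum_{k<m}\sum_{r\in K_0}\|[u_r-1,T^k(1-p)]\|_2^2$. For fixed $m$, the quantity $E(p)$ is bounded, and it tends to 0 as $p\to1$ strongly.

Fix $m$ large. By (8), some $p'=1_{(t,1]}(h)$ with $t\in[\frac13,\frac23]$ satisfies
$$\|dp'\|^2\le\tfrac12\|dp\|^2+CE(p),\qquad\|p'-h\|_1\le3m\|dp\|^2,\qquad1-p'\le3T^m(1-p).\tag{9}$$
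Suppose we have finite projections $p_i\to1$ with $\|dp_i\|$ bounded. Then (9) halves $\limsup\|dp_i\|^2$ and preserves convergence to 1. Iterating and diagonalizing proves the lemma. So it remains to find such a sequence.

*Step 2: a bounded sequence.* Let $x$ run through the squares of a cutoff sequence, so that $x\in L^1$. Constants do not depend on $x$. Put $\eta=1/(12m)$, and choose a finite projection $p$ at which
$$\Phi(p)=\|dp\|^2+\eta\,\tau(x(1-p))$$
is within 1 of its infimum. By (1) and (9),
$$-1\le\Phi(p')-\Phi(p)\le-\tfrac14\|dp\|^2+C\|dp\|+C .$$
So $\|dp\|\le C$.

Put $y=(1-p)x(1-p)$, $\xi=(y-\frac18)_+$ and $q_t=1_{(t,1]}(\xi^2)$ for $0<t<1$. Then $\|d\xi\|\le C$, $q_t\le1-p$, and
$$-1\le\Phi(p+q_t)-\Phi(p)\le C+2\|dq_t\|^2-\tfrac\eta8\tau(q_t).$$
Integrating and using (7) gives $\|\xi\|_2^2\le C+C\|\xi\|_2$. So $1_{(1/4,1]}(y)$ has bounded trace. Therefore $q=1-p-1_{(1/4,1]}(y)$ satisfies $q\equiv1$, $\|dq\|\le C$ and $qxq\le q/4$.

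Let $a=(1-x)q$, so that $a^*a\ge q/2$. Its range projection is $q'=a(a^*a+1-q)^{-1}a^*$. We have $q'\equiv1$, and $\|dq'\|\le C$ by the Leibniz inequality. Also $q'\le2(1-x)^2\to0$ strongly. The projections $1-q'$ form the required sequence. ∎

Say that a near-representation $\pi$ *lifts* if there are a projection $e\in\widetilde N$ and a representation $\rho:\Gamma\to U(e\widetilde Ne)$ such that each $\rho(g)$ has image $\pi(g)\in Q(N)\subset Q(\widetilde N)$.

**Lemma 4.5.** *Let $\pi$ be a near-representation of any Kazhdan group $\Gamma$. Let $a_1,\dots,a_k\in N$ have images commuting with $\pi(\Gamma)$, and put $\Psi(x)=\sum a_i^*xa_i$. Suppose that*
$$\textstyle\sum a_ia_i^*\le1,\qquad0\le1-\Psi(1)\in L^1,\qquad\|\Psi\|_{L^2\to L^2}<1 .$$
*Then $\pi$ lifts.*

*Proof.* The map $\Psi$ is a contraction on $L^1$ and on $N$. By interpolation it has norm less than 1 on $L^q$ for $1<q<\infty$.

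If $x$ lifts $\pi(g)$, then $\Psi(x)-x\in J$. So $\Psi^n(x)$ converges strongly to a $\Psi$-fixed lift $\phi(g)$ of $\pi(g)$, which does not depend on $x$. The function $\phi$ is positive definite, because each $\Psi^n$ is completely positive. For $y=\phi(g)$,
$$\Psi(y^*y)-y^*y=\sum_i|[y,a_i]|^2+y^*(1-\Psi(1))y\in L^1 .$$
Summing the iterates of $\Psi$ shows that $\phi(1)-y^*y\in L^q$ for all $q>1$. Likewise $0\le1-\phi(1)\in L^q$. So $\psi=\phi+1-\phi(1)$ is a unital positive definite lift of $\pi$, and $1-\psi(g)^*\psi(g)\in L^q$ for all $q>1$.

Dilate: $\psi(g)=e_0\rho_0(g)e_0$, where $e_0=1_N$ and $\rho_0:\Gamma\to U(\widetilde N)$ is a representation. Since $|(1-e_0)\rho_0(g)e_0|^2=e_0-\psi(g)^*\psi(g)$, we have $[\rho_0(g),e_0]\in L^p$ for every $p>2$.

Apply Lemma 4.1 to $\operatorname{Ad}\rho_0$. Put $d_1b=(b(r))_{r\in K_0}$ and $B=dd^*+d_1^*d_1$. Then $d_1d=0$, and $B\ge c$ on $(L^2)^Y$. Since $B$ is a matrix over the group ring, it is bounded on every $(L^p)^Y$. Fix a small $\lambda>0$. By interpolation, $1-\lambda B$ has norm less than 1 on $(L^p)^Y$ for some $p\in(2,4]$.

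The elements $h_n=(1-\lambda d^*d)^ne_0$ are convex combinations of conjugates of $e_0$, and $dh_n=(1-\lambda B)^nde_0$ decays geometrically in $L^p$. So $h_n-e_0$ converges in $L^p$, to $h-e_0$ say, where $0\le h\le1$ commutes with $\rho_0(\Gamma)$. As $h-h^2\in L^p$, the invariant projection $e_1=1_{(1/2,1]}(h)$ satisfies $e_1-e_0\in L^p\cap\widetilde N\subset L^4$.

Put $w=e_1e_0$. A product of two elements of $L^4$ is in $L^2$. Hence $w^*w\equiv e_0$, $ww^*\equiv e_1$, and
$$\psi(g)-w^*\rho_0(g)w=e_0(1-e_1)\rho_0(g)(1-e_1)e_0\in J .$$
The polar part $w_0$ of $w$ satisfies $w_0\equiv w$, and $e_1-w_0w_0^*$ is finite. Since $1-e_0\sim1$, we can add to $w_0$ a partial isometry with final projection $e_1-w_0w_0^*$ and initial projection under $1-e_0$. This gives a partial isometry $w_1\equiv w$ with $w_1w_1^*=e_1$. Then $w_1^*\rho_0w_1$ lifts $\pi$. ∎

**Proposition 4.6.** *Let $\pi$ be a near-representation of $G$ and $\varepsilon>0$. There is $v\in U(\widetilde N)^S$ such that each $v_s$ lifts $\pi(\sigma(s))\oplus1$ and $\operatorname{def}(v)<\varepsilon$.*

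*Proof.* The four projections
$$f_Pf_{P'},\qquad(1-f_P)(1-f_{P'}),\qquad y=(1-f_P)f_{P'},\qquad y'=f_P(1-f_{P'})$$
sum to 1 and commute with $\pi(PP')\supset\pi(\sigma(G))$. Lift them to a partition of unity in $N$, and treat the four corners separately. A tuple of unitaries in a corner $e\widetilde Ne$ is always extended by $1-e$.

*First corner.* Here $f_{PP'}=1$, by Lemma 4.3. Take $p_i$ from Lemma 4.4 for $PP'$, and put $q_i=1-p_i$. For each generating involution $s$, let $v_{i,s}$ be the sign of $q_iu_sq_i$, a self-adjoint unitary of $q_iNq_i$. It lifts $\pi(s)$, and $\|v_{i,s}-u_sq_i\|_2\to0$. By induction, $\|v_{i,w}-u_wq_i\|_2\to0$ for every word $w$.

If $w=1$ in $PP'$, then $\|(u_w-1)q_i\|_2\to0$. So evaluating words that represent the elements $\sigma(s)$, $s\in S$, gives lifts whose defect tends to 0.

*Second corner.* Here $f_P=f_{P'}=0$. Proposition 4.2 for $P'$ gives $z\equiv1$. By (3), the map $\Psi=zT^m(\cdot)z$ on $zNz$ has $L^2$-norm at most $\frac34$. It satisfies the other hypotheses of Lemma 4.5 for $\pi|_P$, with the $a_i$ scalar multiples of compressed words in the lifts of $P'$. So $\pi|_P$ lifts to some $\rho:P\to U(e\widetilde Ne)$. We now work in $e\widetilde Ne$, which has the same quotient $Q$.

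The supremum of the finite projections in $\rho(P)'$ belongs to $I_P=J$. Remove it from $e$. Then $\rho(P)'\cap J=0$.

If $x$ lifts an element of $\pi(P)'\cap Q$, then $g\mapsto\rho(g)x\rho(g)^*-x$ is an $L^2$-valued cocycle, bounded by property (T). The circumcenter of the orbit of $x$ lies in the closed convex hull of that orbit. It is therefore a bounded operator in $\rho(P)'$ congruent to $x$.

Thus $\rho(P)'\to\pi(P)'\cap Q$ is a $*$-isomorphism. So $\pi|_{P'}$ lifts to a representation commuting with $\rho$ and agreeing with it on $P\cap P'$. Hence $\pi|_{PP'}$ lifts, and so does $\pi\circ\sigma$.

*Third corner.* Put $y_i=\pi(g_i)y\pi(g_i)^*=(1-f_{P_i})f_{P_i'}$. By Proposition 3.1(c) and monotonicity,
$$y_0,y_1\le y,\qquad y_0y_1=0.\tag{10}$$
So $\pi(g_0)y$ and $\pi(g_1)y$ are isometries in $yQy$ with orthogonal ranges, and they commute with $\pi(\sigma(G))y$. By polar decomposition, lift them to partial isometries $w_0,w_1$ of the corner, with orthogonal ranges and with $1-w_i^*w_i$ finite. The map $\Psi(x)=\frac12\sum w_i^*xw_i$ has $L^2$-norm at most $2^{-1/2}$. By Lemma 4.5, this corner of $\pi\circ\sigma$ lifts.

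*Fourth corner.* Since $y'=\pi(j)y\pi(j)^*$, the same argument applies with $jg_ij^{-1}$ in place of $g_i$. ∎

## 5. Proof of Theorem C

**Lemma 5.1.** *For every orthogonal representation $V$ of $G$, pullback along $\sigma^2$ annihilates $H^2(G,V)$.*

*Proof.* Let $c\in H^2(G,V)$. If $g\in G$ centralizes a subgroup $L$, then $g$, acting on coefficients, fixes $c|_L$.

In this proof let $f_\Gamma$ be the orthogonal projection onto $V^\Gamma$. Split the $PP'$-module $V$ into four summands as in Proposition 4.6. The relations (10) hold again.

Let $W=(1-f_P)(1-f_{P'})V$. The $W$-component of $c|_P$ is fixed by $P'$. It is therefore fixed by a lazy average over generators of $P'$, which has norm less than 1 on $W$. So it vanishes. Since $H^0(P,W)=H^1(P,W)=0$, inflation–restriction shows that $H^2(PP',W)\to H^2(P,W)$ is injective. Hence the $W$-component of $c|_{PP'}$ vanishes.

Put $c_1=c|_{\sigma(G)}$. Since $g_ic_1=c_1$, we have
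$$yc_1=g_i^{-1}y_ic_1=g_i^{-1}y_i\,yc_1 .$$
The operator $\frac12\sum g_i^{-1}y_i$ has norm at most $2^{-1/2}$ and fixes $yc_1$, so $yc_1=0$. Likewise $y'c_1=0$.

Thus $\sigma^*c$ comes from the trivial module $V^{PP'}$. Since $H_1(G,\mathbb R)=0$, the Künneth formula shows that pullback on $H^2$ with trivial real coefficients is additive for products of homomorphisms with commuting images. So Proposition 3.1(d) gives $\alpha^*=2\alpha^*$ and $\sigma^*=2\alpha^*=0$ on such classes. Hence $(\sigma^2)^*c=0$. ∎

For tuples, let $\operatorname{dist}$ denote the maximum of the $L^2$-distances between coordinates.

**Proposition 5.2.** *There is $C$ such that, for every $(N,\tau)$, $\delta>0$ and $u\in U(N)^S$ with $\operatorname{def}(u)\le\delta$, there are $k$ and $v\in U(M_k(N))^S$ with*
$$\operatorname{def}(v)\le\delta/2,\qquad\operatorname{dist}(v,\sigma^3u\oplus1)\le C\delta .$$

*Proof.* By rescaling the trace, take $\delta=1$. Suppose that $(N_n,\tau_n,u_n)$ is a counterexample for $C=n$.

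*Step 1: a limit algebra.* Let $\mathcal B=\prod N_n$ be the algebra of bounded sequences. Let $\mathcal F$ be the ideal of sequences whose support projections have bounded traces. Modulo null vectors, $\mathcal F$ is a Hilbert algebra for the inner product $\lim_\omega\tau_n(y_n^*x_n)$. Let $\mathcal N$ be its left von Neumann algebra, with the natural semifinite trace [Di].

Left multiplication gives a $*$-homomorphism $\lambda:\mathcal B\to\mathcal N$. The space $\lambda(\mathcal F)$ is dense in $L^2(\mathcal N)$, and $\|\lambda(x)\|_2=\lim_\omega\|x_n\|_2$ for $x\in\mathcal F$.

Suppose $x\in\mathcal B$ and $\sup\|x_n\|_2\le1$. For $t>0$, the sequence $(x_n1_{(t,\infty)}(|x_n|))$ lies in $\mathcal F$ and is within $t$ of $x$ in norm. By lower semicontinuity, $\|\lambda(x)\|_2\le1$.

So $\bar u=\lambda((u_n))$ defines a near-representation of $G$. The conjugates of the supports of its defects generate a $\sigma$-finite invariant projection, off which $\bar u$ is an exact representation. Hence the conclusion of Proposition 4.6 holds for $\bar u$.

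*Step 2: removing errors of large operator norm.* Let $0<\eta<1$. Proposition 4.6 gives self-adjoint $a_s\in J(\widetilde{\mathcal N})$ such that the tuple $e^{ia_s}((\sigma\bar u)_s\oplus1)$ has defect less than $\eta$. The exponential is $L^2$-Lipschitz, so we may assume that $a_s=\lambda((a_{n,s})_n)$ with $(a_{n,s})_n\in M_k(\mathcal F)$ self-adjoint. Put
$$v_{n,s}=e^{ia_{n,s}}((\sigma u_n)_s\oplus1).$$
Then $\operatorname{dist}(v_n,\sigma u_n\oplus1)\le C_\eta$, with $C_\eta$ independent of $n$.

Fix $r\in\mathrm{Rel}$. Put $x_n=v_{n,r}-1$ and $y_n=((\sigma u_n)_r-1)\oplus0$. Then $(x_n-y_n)\in M_k(\mathcal F)$, and $\|y_n\|_2\le A$, where $A$ depends only on $\sigma$ and the presentation. For every projection $(p_n)\in M_k(\mathcal F)$,
$$\lim_\omega\|x_np_n\|_2=\|\lambda(x)\lambda(p)\|_2<\eta .$$
Apply this first to the right support of $x_n-y_n$, and then to $1_{(\eta,\infty)}(|x_n|)$. For $\omega$-almost all $n$ we obtain
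$$\|x_n\|_2\le A+1,\qquad\|x_n1_{(\eta,\infty)}(|x_n|)\|_2\le\eta.\tag{11}$$

*Step 3: removing the remaining errors.* For $\eta=1/m$, choose $n_m\ge m(1+C_{1/m})$ such that (11) holds for all relators. Call the resulting tuple $v^{(m)}$ and its algebra $L_m$. Put
$$\mathcal U=\prod U(L_m)\big/\{(w_m):\lim_\omega\|w_m-1\|_2=0\}.$$

In the Hilbert space ultraproduct of the $L^2(L_m)$, let $V$ consist of the classes of self-adjoint sequences $(b_m)$ with $\lim_\omega\|b_m\|=0$. A diagonal argument shows that $V$ is a closed real subspace. Since $\|e^{ib}-1-ib\|_2\le\|b\|\|b\|_2$, the map $(b_m)\mapsto(e^{ib_m})$ identifies $V$ with an abelian normal subgroup of $\mathcal U$. Conjugation acts on it orthogonally.

By (11), the tuples $v^{(m)}$ define a homomorphism $G\to\mathcal U/V$. The obstruction to lifting it to $\mathcal U$ lies in $H^2(G,V)$. By Lemma 5.1, its composite with $\sigma^2$ lifts. So there are tuples $w^{(m)}$ at bounded distance from $\sigma^2v^{(m)}$ with $\lim_\omega\operatorname{def}(w^{(m)})=0$. For large $m$,
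$$\operatorname{dist}(w^{(m)},\sigma^3u_{n_m}\oplus1)\le C(1+C_{1/m})<n_m .$$
This contradicts the choice of $u_{n_m}$. ∎

*Proof of Theorem C.* By Higman's theorem, we may assume that $H$ is finitely presented. Take $G$ from Proposition 3.1. We may also assume that $0<\delta=\operatorname{def}(u)<\infty$.

Iterating Proposition 5.2 gives tuples $u^{(i)}$ in $\widetilde N$ with $u^{(0)}=u\oplus1$ and
$$\operatorname{def}(u^{(i)})\le2^{-i}\delta,\qquad\operatorname{dist}(u^{(i+1)},\sigma^3u^{(i)})\le C2^{-i}\delta .$$
For $h\in X$ we have $\sigma^3(h)=h$ in $G$. Hence $\|u^{(i+1)}_h-u^{(i)}_h\|_2\le C2^{-i}\delta$. So $u^{(i)}_h$ converges $*$-strongly to a unitary $\rho(h)$ within $C\delta$ of $u_h\oplus1$. Every relation of $H$ follows from $\mathrm{Rel}$, so it holds in the limit. ∎

**Corollary 5.3.** *In Theorem C, suppose that $H$ is Kazhdan. There is $C_0$ such that, for every separable McDuff II₁ factor $M$ and $u\in U(M)^S$, some representation $x:H\to U(M)$ satisfies $\|x(h)-u_h\|_2\le C_0\operatorname{def}(u)$ for $h\in X$.*

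*Proof.* Assume $\delta=\operatorname{def}(u)>0$, and take $\rho$ from Theorem C. Project $e_0=1_M$ onto the $\rho(H)$-invariant vectors of $L^2(\widetilde M)$, and take the spectral projection above $\frac12$. This gives an invariant projection $e_1$ with $\|e_1-e_0\|_2\le C\delta$.

Form $w_1$ as at the end of the proof of Lemma 4.5. Then $\|w_1-e_0\|_2\le C\delta$, and $w_1^*w_1$ commutes with $e_0$. Extend $w_1^*\rho w_1$ trivially to $p=e_0\vee w_1^*w_1$. We obtain a representation $\rho_1$ in $p\widetilde Mp$ with $\tau(p-e_0)\le C\delta^2$ and $\|\rho_1(h)-u_h\|_2\le C\delta$.

Write $M=M_0\bar\otimes\mathcal R$, with each $u_h$ within $\delta$ of a contraction $b_h\in M_0$. After conjugating by a unitary equal to 1 on $e_0$, we have $p=1\otimes p_0$ with $p_0\in\widetilde{\mathcal R}$. An isomorphism $p_0\widetilde{\mathcal R}p_0\cong\mathcal R$ gives an $L^2$-contractive isomorphism $p\widetilde Mp\to M$ sending $b_h\otimes p_0$ to $b_h\otimes1$. Compose it with $\rho_1$. ∎

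Suppose that $M$ is also locally universal. Then $L(G)\subset M^\omega$, which gives the following.

$(*)$ For $w\in H\setminus\{1\}$, there are $v\in U(M)^S$ of arbitrarily small defect for which the representation $y$ supplied by Corollary 5.3 satisfies $|\tau(y(w))|<\frac14$.

## 6. Omitting types

Let $H=\langle X\rangle$ be a recursively presented Kazhdan group. For a representation $x$ of $H$ in a tracial algebra, put $\ell_x(w)=\|x(w)-1\|_2$. Distances between representations are measured on $X$. Property (T), applied to $\xi\mapsto x(g)\xi y(g)^*$ and the vector 1, gives
$$\sup_{w\in H}|\ell_x(w)-\ell_y(w)|\le\kappa\operatorname{dist}(x,y).\tag{12}$$

Let $\Lambda=\bigoplus_{n\in I}\Lambda_n$ be a countable, possibly empty, direct sum of finitely generated groups. Let $F_\infty$ be free on $c_1,c_2,\dots$. Let $\mathcal T$ be the compact metrizable space of normalized positive definite class functions on $\Lambda*F_\infty$ that vanish on $\Lambda\setminus\{1\}$. Each $t\in\mathcal T$ generates a tracial von Neumann algebra $M_t\supset L(\Lambda)$. The $c_i$ play the role of the witnessing constants in [Ea]. The next lemma is standard.

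**Lemma 6.1.** *For comeagre many $t$, the $c_i$ are dense in $U(M_t)$ and $M_t$ is e.c.*

*Proof.* A basic open set constrains only finitely many $c_i$. The others can be reinterpreted as arbitrary unitaries in any tracial extension.

So, for self-adjoint $a$ in the group ring over $\mathbb Q(i)$ and rational $\varepsilon>0$, the open set $\{t:\exists k\ \|c_k-e^{ia}\|_2<\varepsilon\}$ is dense. This proves the first assertion.

Now take a finite system of strict rational inequalities with parameters among the $c_i$. Let $O$ be the open set of $t$ for which some tuple of the $c_i$ solves it. If the system is solvable in an extension of $M_t$, then $t\in\overline O$. It suffices to discard the countably many nowhere dense sets $\overline O\setminus O$. ∎

Given $f_-,f_+:H\to\mathbb R$, call a representation $x$ *admissible* if $f_-\le\ell_x\le f_+$.

**Proposition 6.2.** *Suppose that $M_t$ contains an admissible representation for a nonmeagre set of $t$. Let $\varepsilon>0$ be rational. Then there are an admissible $x$ and a finite $I_0\subset I$ with the following property. For every rational $a$ there are sets $A_a,B_a$ of words in $X$, computably enumerable (c.e.) relative to the word problem of $\Lambda'=\bigoplus_{n\in I_0}\Lambda_n$, such that*
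$$\{f_+\le a\}\subset A_a\subset\{\ell_x<a+\varepsilon\},\qquad\{f_-\ge a\}\subset B_a\subset\{\ell_x>a-\varepsilon\}.$$

*Proof.* Choose a rational $\eta>0$ with $2\kappa\eta<\varepsilon$. By Lemma 6.1, there is a tuple $\bar c=(c_h)_{h\in X}$ of constants for which
$$D=\{t:M_t\text{ contains an admissible }x\text{ with }\operatorname{dist}(x,\bar c)\le\eta\}$$
is nonmeagre. So $D$ is dense in some nonempty open set $O$.

Choose $t_0\in D\cap O$, with witness $x$. Choose finitely many non-strict rational inequalities that hold at $t_0$ and define a subset of $O$. They involve only some $\Lambda'$ as in the statement and some $c_1,\dots,c_k$, which we take to include $\bar c$.

Let $Z$ be the set of traces on $\Lambda'*F_k*H$ that vanish on $\Lambda'\setminus\{1\}$, satisfy these inequalities, and satisfy $\|h-c_h\|_2\le\eta$ for $h\in X$. Each $s\in Z$ gives a representation $x_s$ of $H$. The pair $(t_0,x)$ gives a point of $Z$. We claim that
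$$f_--2\kappa\eta\le\ell_{x_s}\le f_++2\kappa\eta\qquad(s\in Z).\tag{13}$$

Tensor the algebra of $s$ with $L(\bigoplus_{n\in I\setminus I_0}\Lambda_n)$. Interpret a fresh tuple $\bar c'$ of constants as $(x_s(h))_{h\in X}$, and the unused constants as 1. This defines a point $t\in O$. Take $t_n\in D$ tending to $t$, with witnesses $x_n$.

In the tracial ultraproduct $\prod_\omega M_{t_n}$, the tuple $\bar c'$ defines a representation of $H$ with the same trace as $x_s$. It is within $2\eta$ of the admissible representation $(x_n)_\omega$. Now (12) proves (13).

Define
$$A_a=\{w:\ell_{x_s}(w)<a+\varepsilon\text{ for all }s\in Z\},\qquad B_a=\{w:\ell_{x_s}(w)>a-\varepsilon\text{ for all }s\in Z\}.$$
The required inclusions follow from (13) and from the point $(t_0,x)$.

Finally, regard $Z$ as a set of functions from a finitely generated free group to the closed unit disc. It is defined by a list of closed semialgebraic conditions over $\mathbb Q$: positive definiteness, conjugation invariance, the value 1 on relators, and the conditions above. This list is enumerable from the word problem of $\Lambda'$.

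By compactness, $w\in A_a$ if and only if some finite part of the list is inconsistent with $\ell_{x_s}(w)\ge a+\varepsilon$. Inconsistency of a finite system is decidable, by Tarski's theorem. So $A_a$ is relatively c.e. The same argument applies to $B_a$. ∎

## 7. Proofs of Theorems A and B

For disjoint c.e. sets $W_0,W_1$ of positive integers, put
$$H(W_0,W_1)=\mathrm{EL}_3\Big(\mathbb F_2\langle p,q\rangle\big/\big(pq^np\ (n\in W_0),\ \ pq^np-p\ (n\in W_1)\big)\Big).$$
This group is Kazhdan. It is recursively presented, because the ideal is c.e. Words for the elementary matrices $w_n=e_{12}(pq^np)$ are computable from $n$. Put $w_*=e_{12}(p)$.

The ring acts on the vector space with basis $b_0,b_1,\dots$ as follows: $qb_n=b_{n+1}$, $pb_n=0$ for $n\in W_0$, and $pb_n=b_0$ otherwise. In this module $pq^np=p\neq0$ for $n\notin W_0$. Hence
$$w_n=1\iff n\in W_0,\qquad w_n=w_*\ne1\quad(n\in W_1).$$
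If $W_1=\emptyset$, the ideal is monomial, and the word problem is Turing equivalent to $W_0$.

### Proof of Theorem A

Take $W_0,W_1$ recursively inseparable, $H=H(W_0,W_1)$, and $\Lambda$ trivial.

The representations $y:H\to U(N\bar\otimes\mathcal R)$ with $\ell_y(w_*)\ge1$ form a separable metric space. By (12), it has a countable subset $\{y_k\}$ such that every such $\ell_y$ is uniformly within $\frac1{10}$ of some $\ell_{y_k}$.

Fix $k$ and put $f_\pm=\ell_{y_k}\pm\frac1{10}$. We claim that only meagre many $M_t$ contain an admissible representation. Otherwise apply Proposition 6.2 with $\varepsilon=\frac1{10}$. The c.e. sets $A_{3/5}$ and $B_{2/5}$ together contain all words. Moreover:

* if $n\in W_0$, then $\ell_x(w_n)=0$, so $w_n\notin B_{2/5}$;
* if $n\in W_1$, then $\ell_x(w_n)\ge\frac9{10}$, so $w_n\notin A_{3/5}$.

Enumerating both sets until $w_n$ appears would therefore separate $W_0$ from $W_1$ recursively. This proves the claim.

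By the Baire category theorem and Lemma 6.1, some e.c. factor $M=M_t$ contains no admissible representation for any $k$.

Suppose that a locally universal factor $L$ embeds into both $M$ and $N$. By $(*)$, the factor $L\bar\otimes\mathcal R$ contains a representation $y$ with $\ell_y(w_*)\ge1$. Since $L\bar\otimes\mathcal R$ embeds into $N\bar\otimes\mathcal R$, this $y$ is admissible for some $k$. But $L\bar\otimes\mathcal R$ also embeds into $M\bar\otimes\mathcal R\cong M$, a contradiction.

An enforceable factor would be locally universal and would embed into every e.c. factor. Taking it as $N$ shows that none exists. ∎

### Proof of Theorem B

Let $H=\langle X\rangle$ be a recursively presented Kazhdan group, with $G$ and $C_0$ as in Corollary 5.3. For $x,y\in U(M)^X$ and unitaries $a,b$, put
$$\Theta(x,y,a,b)=\max_{h,k\in X}\max\big\{\|[ax_ha^*,y_k]\|_2,\ \|bx_hb^*-ax_ha^*y_h\|_2\big\}.$$
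This is 2-Lipschitz in each of $x$ and $y$. Write $u_X=(u_h)_{h\in X}$. With all variables ranging over unitaries, define the sentence
$$\theta_H=\inf_u\sup_v\inf_{a,b}\Big[\operatorname{def}(u)+\big(\Theta(u_X,v_X,a,b)-2C_0\operatorname{def}(v)\big)_+\Big].$$
It expresses a form of Fell's absorption principle.

**Lemma 7.1.** *Let $M$ be a separable e.c. factor.*

1. *If $L(H)$ embeds into $M$, then $\theta_H^M=0$.*
2. *If $\theta_H^M=0$, then some representation $x:H\to U(M)$ has $\ell_x(w)\ge\frac14$ for all $w\ne1$.*

*Proof.* (1) Let $x$ be the given copy of the regular representation $\lambda$. It extends to $G$ in $M*_{L(H)}L(G)$. So for each $\delta>0$ there is $u$ in $M$ with $\operatorname{def}(u)<\delta$ and $\operatorname{dist}(u_X,x)<\delta$.

Given $v$, take $y$ from Corollary 5.3. In $M\bar\otimes L(H)$, the representations $x\otimes1$, $1\otimes\lambda$ and $y\otimes\lambda$ all have the regular trace. They are therefore unitarily conjugate in an iterated tracial HNN extension [Ue]. Since $M$ is e.c., $\inf_{a,b}\Theta(x,y,a,b)=0$ in $M$. Hence $\theta_H^M\le3\delta$.

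(2) Fix a small $\delta>0$. Choose $u$ witnessing $\theta^M_H<\delta$, and take $x$ from Corollary 5.3.

Given $w\ne1$, choose $v$ and $y$ by $(*)$, with $\operatorname{def}(v)<\delta$. There are $a,b$ with $\Theta(x,y,a,b)\le C\delta$. Here and below $C$ does not depend on $w$ or $\delta$. Put $x'=axa^*$ and $x''=bxb^*$. Let $E$ be the conditional expectation onto $x'(H)'\cap M$. Property (T) gives $\|E(y(h))-y(h)\|_2\le C\delta$ for $h\in X$.

The function
$$\varphi(g)=\tau\big(x''(g)^*x'(g)E(y(g))\big)$$
is positive definite. Indeed, with $k_g=x'(g)x''(g)^*$, we have
$$\varphi(g^{-1}h)=\tau\big(k_g^*\,E(y(g)^*y(h))\,k_h\big).$$
Also $\varphi(1)=1$ and $|1-\varphi(h)|\le C\delta$ on $X$. By property (T), $\operatorname{Re}\varphi(w)\ge1-C\delta\ge\frac34$, if $\delta$ was chosen small enough. On the other hand,
$$|\varphi(w)-\tau(y(w))|\le\|x''(w)^*x'(w)-1\|_2\le2\ell_x(w).$$
Since $|\tau(y(w))|<\frac14$, we get $\ell_x(w)\ge\frac14$. ∎

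By the Friedberg–Muchnik theorem in its form for sequences [So], there are c.e. sets $W^n$, $n\in\mathbb N$, none of which is computable from finitely many of the others. Put $H_n=H(W^n,\emptyset)$. Given $I\subset\mathbb N$, form $\mathcal T$ with $\Lambda=\bigoplus_{n\in I}H_n$.

Fix $n\notin I$. On $H_n$, take $f_+=2$ and $f_-=\frac14\cdot1_{H_n\setminus\{1\}}$. Suppose that admissible representations occur for nonmeagre many $t$. Proposition 6.2, with $\varepsilon=\frac18$, gives a set $B_{1/4}$ consisting of exactly the nontrivial words. So the complement of $W^n$ is c.e. relative to finitely many $W^k$ with $k\in I$. Then $W^n$ is computable from them, a contradiction.

By the Baire category theorem, there is a separable e.c. factor $M_I\supset L(\Lambda)$ that contains no admissible representation of $H_n$ for any $n\notin I$. By Lemma 7.1,
$$\theta_{H_n}^{M_I}=0\iff n\in I .$$
So the factors $M_I$, $I\subset\mathbb N$, have pairwise distinct theories. ∎
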